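\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\tg}{\widetilde{\mathbf{g}}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\Ax}{\mathbb{A}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\pr}{\partial}
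\newcommand{\les}{\lesssim}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\begin{center}
{\Large\bf Optimality of the $L^2$ curvature bound for the eikonal equation and for Strichartz estimates on vacuum space-times}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.4cm}

{\bf Abstract.} The proof of the bounded $L^2$ curvature theorem depends on solving the eikonal equation on a vacuum space-time whose curvature lies in $L^2$. It has been expected that no weaker assumption allows this. We prove it in a strong form. Take the closure of the smooth vacuum metrics near Minkowski space in a Sobolev norm which is weaker than $H^2$, even by a logarithm. For a generic metric in this closure, a generic point is not an interior point of any maximizing causal curve, and no open set carries a $C^1$ optical function. We also prove that for every $s<2$ the Strichartz estimates lose a positive number of derivatives on smooth vacuum space-times which are small in $H^s$.

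\section{Introduction}

This paper concerns rough solutions of the Einstein vacuum equations
\begin{equation}\label{eve}
\Ric(\g)=0
\end{equation}
in dimension $3+1$. Their initial data are a Riemannian metric $\bar g$ and a symmetric tensor $k$ on a three dimensional manifold $\Sigma_0$, subject to
\begin{equation}\label{constraints}
\Phi(\bar g,k):=\big(R(\bar g)-|k|^2+(\tr k)^2,\ \mathrm{div}\,k-d\,\tr k\big)=0.
\end{equation}
One would like to know how rough the data may be, and how much of Lorentzian geometry survives in their development. The reference result is due to Klainerman, Rodnianski and Szeftel.

\begin{theorem}[\cite{KRS}, and section 2.7 of \cite{Sz}]\label{th:krs}
Consider a smooth asymptotically flat solution of \eqref{eve} with a maximal foliation $\Sigma_t$. Suppose that $k$, $\nabla k$ and the curvature of $\bar g$ are small enough in $L^2(\Sigma_0)$, and that the volume radius of $\Sigma_0$ on scales $\le1$ is at least $1/2$. Then the curvature of $\g$ stays small in $L^2(\Sigma_t)$ for $0\le t\le1$. Moreover, for each $\omega\in\mathbb{S}^2$, the eikonal equation
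\begin{equation}\label{eik}
\g^{\alpha\beta}\pr_\alpha f\,\pr_\beta f=0
\end{equation}
has a solution on $0\le t\le 1$, asymptotic to $x\cdot\omega$ on $\Sigma_0$, whose null generators form no caustics and do not cross.
\end{theorem}

These optical functions are the phases of a parametrix for $\square_\g$, which satisfies the Strichartz estimates without loss \cite{SzStr}. The data in Theorem \ref{th:krs} are in $H^2\times H^1$, half a derivative above the scaling exponent $3/2$. Nevertheless, \cite{KRS} and \cite{Sz} assert that the theorem is critical for the causal geometry, in the sense that the radius of injectivity of null hypersurfaces cannot be bounded below with less than $L^2$ curvature. This assertion is the reason given in section 1.2 of \cite{KRS} for conjecturing that the theorem is sharp. We are not aware of a proof of it for solutions of \eqref{eve}.

We prove the assertion, and we show that the failure is much more severe than a lack of uniform bounds. Precise statements are in section \ref{sec:main}.

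\begin{theorem}[Informal version]\label{th:informal}
Let $3/2<s<2$.
\begin{enumerate}
\item In the $H^s$ closure of the smooth vacuum metrics near Minkowski space, the following holds for a generic metric. Through a generic point there passes no maximizing causal curve, however short. Equation \eqref{eik} has no $C^1$ solution with $df\neq0$ on any open set.
\item There are smooth vacuum metrics, converging to the Minkowski metric in $H^s$, on which the Strichartz estimates fail by a positive number of derivatives.
\end{enumerate}
\end{theorem}

\begin{remark}
For $s>2$, vacuum metrics satisfy the Strichartz estimates with an arbitrarily small loss \cite{KRrough}, \cite{SmTa}, \cite{Wang}. At $s=2$, null hypersurfaces are controlled by \cite{KRflux}, \cite{KRinj}, \cite{Sz}. Hence $s=2$ is the exact threshold for both properties.
\end{remark}

\begin{remark}
We do not prove that the Cauchy problem is ill posed below $H^2$. Our metrics exist on the whole slab $0\le t\le1$ and their Christoffel symbols are small in $L^1_tL^\infty_x$. What we show is that a theory below $H^2$ can use neither optical functions of the metric, nor double null or Gaussian coordinates, nor lossless Strichartz estimates. For the timelike minimal surface equation, a theory which tolerates such losses was developed in \cite{AIT}.
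\end{remark}

\begin{remark}
The earlier counterexamples are of a different kind. Lindblad \cite{Li} treats a model equation, and the example of Ettinger and Lindblad \cite{EL} at $s=2$ concerns wave coordinates. Trapped surfaces at the scaling exponent are studied in \cite{AL}, \cite{LM}. Smith and Sogge \cite{SmSo} and Smith and Tataru \cite{SmTa2} disproved Strichartz estimates for rough metrics by trapping a beam along a ray. We use their idea, but they prescribe the metric freely, whereas in vacuum the tidal forces are trace free. For backgrounds coming from the compressible Euler equations, see \cite{Av}. The first part of Theorem \ref{th:informal} is modelled on Zamfirescu's theorem that most points of most convex surfaces are endpoints \cite{Za}.
\end{remark}

The underlying mechanism is classical: shear focuses geodesics at second order \cite{Pe}, \cite{HE}. A gravitational wave of amplitude $a$, concentrated at scale $\la^{-1}$ near a point, should act as a lens of strength $a^2\la$, and its $H^s$ norm is $a\la^{s-3/2}$. For $a\sim\la^{-1/2}$ the strength is fixed, while the norm tends to zero precisely when $s<2$. The proof turns this computation into exact solutions in four steps.

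{\em
\begin{enumerate}
\item[{\bf A}] Correct a dispersing linear wave, with possibly large $H^2$ norm, to an exact vacuum metric on a unit time interval.
\item[{\bf B}] Insert a lens at any point of a background which may already contain many lenses. To ensure dispersion, send the wave along a ray without conjugate points, found by an area comparison.
\item[{\bf C}] Show that the effect of a lens survives uniformly small changes of the metric, and apply Baire's theorem.
\item[{\bf D}] Align $\la^\delta$ lenses along one ray so that they form a stable waveguide.
\end{enumerate}
}

Section \ref{sec:main} states the results and section \ref{sec:prelim} collects standard estimates. Steps {\bf A} to {\bf D} occupy sections \ref{sec:correct} to \ref{sec:strich}. Two lemmas are proved in the appendices.

\section{Main results}\label{sec:main}

\subsection{Vacuum metrics below $L^2$ curvature}

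Let $\M=[0,1]\times\R^3$, with coordinates $(t,x)$ and Minkowski metric $\m$. From now on $\pr$ and $\nabla$ denote the space-time and the spatial coordinate gradients. Fix a nonincreasing weight $\varpi:[0,\infty)\to(0,1]$ such that
$$\lim_{r\to\infty}\varpi(r)=0,\qquad \varpi(r)\ge(1+r)^{-\theta}\ \text{ for some }\theta<1/2.$$
For $u\in C([0,1];L^6(\R^3))$ set
\begin{equation}\label{norm}
\norm{u}_\varpi=\sup_{t}\norm{(1+|D|)\varpi(|D|)\pr u(t)}_{L^2}+\int_0^1\norm{\pr u(t)}_{L^\infty}dt .
\end{equation}
The weight $(1+r)^{s-2}$ corresponds to $H^s$, and $(1+\log(1+r))^{-1/4}$ gives a norm which controls all $s<2$ at once. The excluded weight $\varpi\equiv1$ corresponds to $L^2$ curvature. By the Sobolev inequalities,
\begin{equation}\label{crit}
\sup_t\big(\norm{u(t)}_{L^6}+\norm{u(t)}_{L^\infty}+\norm{\pr u(t)}_{L^3}\big)\les\norm{u}_\varpi .
\end{equation}

\begin{definition}
Let $\ep_0>0$ be small, depending only on $\theta$. We denote by $\Sm$ the set of smooth solutions $\g$ of \eqref{eve} on $\M$ such that $\norm{\g-\m}_\varpi<\ep_0$ and all derivatives of $\g$ of order $\ge1$ belong to $C([0,1];L^2)$. We denote by $\V$ the closure of $\Sm$ for the norm \eqref{norm}.
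\end{definition}

Thus $\V$ is a complete metric space. By \eqref{crit}, its elements are continuous Lorentzian metrics which solve \eqref{eve} in the sense of distributions.

\subsection{Maximizing curves and endpoints}

Let $\g\in\V$. A causal curve is a Lipschitz curve $\gamma(t)=(t,x(t))$ with $\g(\dot\gamma,\dot\gamma)\le0$ almost everywhere. Its length is $\int(-\g(\dot\gamma,\dot\gamma))^{1/2}dt$. It is \emph{maximizing} if no causal curve with the same extremities is longer. For a smooth metric, a maximizing curve is a reparametrized geodesic without a pair of conjugate points in its interior, and all short causal geodesic segments are maximizing (see section 4.5 of \cite{HE}).

\begin{definition}
Let $p=(t_0,x_0)$ and $0<\rho<\min(t_0,1-t_0)$. We call $p$ a \emph{$\rho$-endpoint} if no maximizing causal curve defined on $[t_0-\rho,t_0+\rho]$ passes through $p$. We call $p$ an \emph{endpoint} if this holds for all such $\rho$.
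\end{definition}

\subsection{Main results}

The first theorem says that a lens can be inserted anywhere, at no cost below $L^2$ curvature.

\begin{theorem}\label{th:lens}
Let $\g\in\Sm$, $p=(t_0,x_0)$ and $0<\rho<\min(t_0,1-t_0)$. There are $\g_n\in\Sm$ with $\norm{\g_n-\g}_\varpi\to0$ such that every causal geodesic of $\g_n$ through $p$ has a pair of conjugate points in $|t-t_0|<\rho$. In addition, $\pr^2(\g_n-\g)\to0$ in $L^q_{loc}(\M)$ for all $q<2$, and
$$\sup_{n,t}\norm{\pr^2(\g_n-\g)(t)}_{L^2}\le C(\g,p)\,\rho^{-1/2}.$$
\end{theorem}

The second theorem describes the generic element of $\V$. A set is residual if it contains a countable intersection of dense open sets.

\begin{theorem}\label{th:generic}
For all $\g$ in a residual, hence dense, subset of $\V$:
\begin{enumerate}
\item the endpoints of $\g$ form a residual subset of $\M$;
\item no nonempty open subset of $\M$ carries a $C^1$ function $f$ with $df\ne0$ and $\g^{\alpha\beta}\pr_\alpha f\pr_\beta f\equiv0$, or with $\g^{\alpha\beta}\pr_\alpha f\pr_\beta f\equiv-1$.
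\end{enumerate}
\end{theorem}

\begin{remark}
The proof is unchanged if the seminorms of $W^{2,q}_{loc}$, $q<2$, are added to the topology. So there are vacuum metrics with both properties whose curvature is in $L^q_{loc}$ for every $q<2$. By contrast, in Theorem \ref{th:krs} every point lies on a null geodesic which is maximizing from $t=0$ to $t=1$ (see the argument in section \ref{sec:nooptical}).
\end{remark}

For the third theorem, let $2\le r<\infty$ and $1/r+1/q=1/2$. On a smooth background, the solutions of $\square_\g\psi=0$ satisfy
\begin{equation}\label{str}
\norm{\pr\psi}_{L^r_tL^q_x(\M)}\le C\norm{\pr\psi(0)}_{H^\nu}
\end{equation}
for $\nu\ge2/r$, with strict inequality if $r=2$.

\begin{theorem}\label{th:strich}
There is an absolute constant $c_0>0$ with the following property. Let $3/2<s<2$ and $\varpi(r)=(1+r)^{s-2}$. There are metrics $\g_n\in\Sm$, in wave coordinates and with maximal initial slice, such that $\norm{\g_n-\m}_\varpi\to0$ and:
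\begin{enumerate}
\item $\g_n$ has a null geodesic, running from $t=0$ to $t=1$, on which every segment of duration $\rho_n$ contains a pair of conjugate points, where $\rho_n\to0$;
\item for every $(r,q)$ as above and every $\nu$ with
$$0\le\nu<\frac{2+c_0(2-s)}{r},$$
the best constant in \eqref{str} for $\g_n$ tends to infinity.
\end{enumerate}
\end{theorem}

We make no attempt to optimize $c_0$.

\section{Calculus inequalities and linear estimates}\label{sec:prelim}

We fix $\g\in\Sm$ and a large parameter $\la$. Constants may depend on $\g$, but not on $\la$.

\subsection{Functions of frequency at most $\la$}

Let $Y$ be a Lebesgue space on $\R^3$, or a space $L^r_tL^q_x$, abbreviated $L^rL^q$, over a subinterval of $[0,1]$. Let $B$ lie between two fixed powers of $\la$. We write $f=\OO_Y(B)$ if, for every multi-index $\alpha$ and every $\ep>0$,
$$\norm{\nabla^\alpha f}_Y\le C_{\alpha,\ep}\,\la^{|\alpha|+\ep}B\qquad\text{for all large }\la .$$
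Such bounds multiply according to H\"older's inequality. The Sobolev inequalities give, for $f\in L^6$ in the second case,
\begin{equation}\label{sob}
f=\OO_{L^2}(B)\Rightarrow f=\OO_{L^\infty}(\la^{3/2}B),\qquad \nabla f=\OO_{L^2}(B)\Rightarrow f=\OO_{L^\infty}(\la^{1/2}B).
\end{equation}
The inequality $\norm{\nabla^jf}_Y\les\norm{f}_Y^{1-j/n}\norm{\nabla^nf}_Y^{j/n}$, with $n$ large, gives
\begin{equation}\label{interp}
\norm{f}_Y\les_\ep\la^\ep B\ \text{ and }\ f=\OO_Y(\la^C)\text{ for some }C\quad\Rightarrow\quad f=\OO_Y(B).
\end{equation}

\subsection{The reduced equations}

Let $\Gamma^\mu(\tg)=\tg^{\alpha\beta}\Gamma^\mu_{\alpha\beta}(\tg)$. Recall that
$$\Ric_{\alpha\beta}(\tg)=-\tfrac12\tg^{\mu\nu}\pr_\mu\pr_\nu\tg_{\alpha\beta}+\tg_{\mu(\alpha}\pr_{\beta)}\Gamma^\mu(\tg)+Q_{\alpha\beta}(\tg)(\pr\tg,\pr\tg).$$
The reduced equations are obtained by replacing $\Gamma^\mu(\tg)$ with the given functions $\Gamma^\mu(\g)$ in the second term. A solution of the reduced equations solves \eqref{eve} if it satisfies \eqref{constraints} and $\Gamma^\mu(\tg)=\Gamma^\mu(\g)$ on one slice (see for instance \cite{Ri}).

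Multiply the reduced equations by $2/\tg^{00}$, so that the coefficient of $\pr_t^2$ is $-1$, and write $\tg=\g+u$. They become $Pu=\N(u)$, where $P$ is the linearization at $\g$. The principal part of $P$ is a scalar multiple of $\g^{\mu\nu}\pr_\mu\pr_\nu$, and its lower order coefficients are in $C([0,1];H^\infty)$. The nonlinearity has the form
\begin{equation}\label{nonlin}
\N(u)=\nabla(F\,u\,\pr u)+F\,\pr u\,\pr u+b\,F\,u\,\pr u+b\,F\,u\,u,
\end{equation}
where each $F$ is a smooth function of $(\g,u)$ and each $b$ is a fixed function in $C([0,1];H^\infty)$. If $\g=\m$, then $P=\square=-\pr_t^2+\Delta$ and $b=0$.

\subsection{Energy and Strichartz estimates}

The following standard estimates hold on any interval $I\subset[0,1]$ containing $t_0$, for functions which are in $L^6$ at each time. For $\nu\ge-1$,
\begin{equation}\label{energy}
\norm{\pr w}_{L^\infty H^\nu}\les\norm{\pr w(t_0)}_{H^\nu}+\norm{Pw}_{L^1H^\nu}.
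\end{equation}
Since $\g$ is smooth, the Strichartz estimates (see \cite{Ta}) give, for $j=0,1$ and $\ep>0$,
\begin{equation}\label{linstr}
\norm{\pr^jw}_{L^2L^\infty}\les\norm{\pr w}_{L^\infty H^{j+\ep}}+\norm{Pw}_{L^1H^{j+\ep}}.
\end{equation}
Finally, a smooth solution of $Pu=\N(u)$ can be continued as long as
\begin{equation}\label{lip}
\norm{u}_{L^\infty L^\infty}\le\ep_0,\qquad\norm{\pr u}_{L^1L^\infty}\le1.
\end{equation}
Under \eqref{lip}, the energy method and the Moser inequalities give
\begin{equation}\label{tame}
\norm{\pr u}_{L^\infty H^j}\les_j\norm{\pr u(t_0)}_{H^j},\qquad j=0,1,2,\dots
\end{equation}

\section{From linear waves to vacuum metrics}\label{sec:correct}

Let $t_0\in[0,1]$. We denote by $\Phi'h$, $\tau'h$ and $\Gamma'h$ the linearizations at $\g$, in the direction $h$, of the constraints, of the mean curvature and of $\Gamma^\mu$ on $\{t=t_0\}$. They depend only on the Cauchy data of $h$.

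\begin{proposition}\label{prop:correct}
Let $1\le\La\le\la^{1/100}$. Let $h\in C^\infty([0,1];H^\infty)$ be a solution of $Ph=0$ such that
\begin{gather}
\pr h=\OO_{L^\infty L^2}(\La\la^{-1}),\qquad(\la h,\pr h)=\OO_{L^1L^\infty}(\La\la^{-1/2}),\label{H1}\\
\Phi'h=\OO_{L^{6/5}}(\la^{-3/2}),\qquad(\tau'h,\Gamma'h)=\OO_{L^2}(\la^{-3/2}).\label{H2}
\end{gather}
Then for large $\la$ there is a smooth vacuum metric $\tg=\g+h+w$ on $\M$, with all derivatives of order $\ge 1$ in $C([0,1];L^2)$, such that
\begin{gather}
\pr w=\OO_{L^\infty L^2}(\la^{-7/6}),\qquad(\la w,\pr w)=\OO_{L^2L^\infty}(\la^{-1/6}),\label{W1}\\
\pr^2w=\OO_{L^\infty L^2}(\la^{-1/6}).\label{W2}
\end{gather}
We have $\Gamma^\mu(\tg)=\Gamma^\mu(\g)$, and $\{t=t_0\}$ has the same mean curvature for $\tg$ and $\g$. If $\g=\m$ and $h$ is invariant under a reflection of $\R^3$, then so is $w$.
\end{proposition}

The Cauchy data of $w$ are provided by the next lemma, which is proved in Appendix \ref{app:data}.

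\begin{lemma}\label{lem:data}
Under the assumptions of Proposition \ref{prop:correct}, there are Cauchy data for $w$ on $\{t=t_0\}$, with $w\in L^6$ and $\pr w\in H^\infty$, such that
$$\pr w(t_0)=\OO_{L^2}(\La^2\la^{-3/2}),$$
and such that on this slice $\g+h+w$ satisfies \eqref{constraints} and has the same mean curvature and the same $\Gamma^\mu$ as $\g$. When $\g=\m$, the construction commutes with reflections.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:correct}]
Let $u=h+w$ solve $Pu=\N(u)$ with these data. The difficulty is the term $w\nabla\pr h$. It is not small relative to the energy of $w$, because $\pr^2h$ is large in $L^2$. We exploit the fact that the low frequencies of $w$ are smaller than its energy indicates. On an interval $I\ni t_0$, we make the bootstrap assumptions \eqref{lip} and
\begin{equation}\label{boot}
X:=\la^{3/10}\norm{\pr w}_{L^\infty H^{-3/10}}+\norm{\pr w}_{L^\infty L^2}+\norm{Pw}_{L^1L^2}\le\la^{-7/6}.
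\end{equation}
By Lemma \ref{lem:data}, they hold if $I$ is short.

\medskip\noindent{\it Step 1: consequences of the bootstrap assumptions.} By \eqref{tame} and \eqref{sob},
\begin{equation}\label{crude}
\pr u=\OO_{L^\infty L^2}(\La\la^{-1}),\qquad(\la u,\pr u)=\OO_{L^\infty L^\infty}(\La\la^{1/2}).
\end{equation}
Hence each $F$ in \eqref{nonlin} is $\OO_{L^\infty L^\infty}(1)$, and
\begin{equation}\label{crudeN}
Pw=\N(u)=\OO_{L^\infty L^2}(\La^2\la^{-1/2}).
\end{equation}
By \eqref{interp} and \eqref{boot}, $\pr w=\OO_{L^\infty L^2}(\la^{-7/6})$ and $Pw=\OO_{L^1L^2}(\la^{-7/6})$. With \eqref{linstr} and \eqref{interp}, this gives \eqref{W1} on $I$. The bounds \eqref{H1}, \eqref{W1} and \eqref{crude} improve \eqref{lip}.

\medskip\noindent{\it Step 2: quadratic estimates.} We omit factors $\la^\ep$ in this step. By \eqref{H1} and \eqref{W1},
\begin{equation}\label{q1}
\norm{\la h\,\pr u}_{L^1L^2}+\norm{\la w\,\pr w}_{L^1L^2}+\norm{\pr u\,\pr u}_{L^1L^2}\les\La^2\la^{-3/2}+\la^{-4/3}.
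\end{equation}
For $\la w\,\pr h$, we split $w$ at frequency $1$ and use $H^{7/10}\subset L^{15/4}$:
$$\norm{w(t)}_{L^{15/4}+L^\infty}\les\norm{\nabla w(t)}_{H^{-3/10}}\le\la^{-3/10-7/6}.$$
Interpolation in \eqref{H1} gives $\norm{\la\pr h}_{L^1(L^{30/7}\cap L^2)}\les\La\la^{4/15}$. Therefore
\begin{equation}\label{q2}
\norm{\la w\,\pr h}_{L^1L^2}\les\La\la^{-1/30-7/6}.
\end{equation}
Interpolation also gives $\norm{\pr h}_{L^1L^{10}}\les\La\la^{-3/5}$ and $\norm{\pr w}_{L^1L^{10}}\les\la^{4/5-7/6}$. Therefore
\begin{equation}\label{q3}
\la^{3/10}\norm{\pr u\,\pr u}_{L^1L^{5/3}}\les\La^2\la^{-13/10}+\la^{-1/15-7/6}.
\end{equation}
Since $\norm{bu}_{L^2}\les\norm{u}_{L^6}\les\norm{\nabla u}_{L^2}$, the last two terms of \eqref{nonlin} are bounded in $L^1L^2$ by
\begin{equation}\label{q4}
\norm{u}_{L^1L^\infty}\norm{\pr u}_{L^\infty L^2}\les\La\la^{-1-7/6}.
\end{equation}

\medskip\noindent{\it Step 3: improvement of \eqref{boot}.} By \eqref{q1}, \eqref{q2} and \eqref{interp}, we have $\la Fu\,\pr u=\OO_{L^1L^2}(\la^{-7/6-1/50})$. We estimate the first term of \eqref{nonlin} by
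$$\la^{3/10}\norm{\nabla f}_{H^{-3/10}}\les\la\norm{f}_{L^2}+\norm{\nabla f}_{L^2},$$
the second by \eqref{q1}, \eqref{q3} and $L^{5/3}\subset H^{-3/10}$, and the others by \eqref{q4}. This yields
$$\la^{3/10}\norm{\N(u)}_{L^1H^{-3/10}}+\norm{\N(u)}_{L^1L^2}\les\la^{-7/6-1/100}.$$
The data contribute $\La^2\la^{-6/5+\ep}\les\la^{-7/6-1/100}$. By \eqref{energy}, $X\les\la^{-7/6-1/100}$, which improves \eqref{boot}.

It follows that we may take $I=[0,1]$. The bound \eqref{W2} follows from \eqref{W1} and \eqref{crudeN}. The other statements follow from Lemma \ref{lem:data} and from uniqueness for the reduced equations.
\end{proof}

\section{Insertion of a lens}\label{sec:lens}

We prove Theorem \ref{th:lens}. Our sign convention is that the Jacobi equation along a geodesic with tangent $U$, in a parallel orthonormal frame $E_i\perp U$, is
\begin{equation}\label{jacobi}
Y''+\mathcal{R}Y=0,\qquad\mathcal{R}_{ij}=\RR(U,E_i,U,E_j),\qquad\tr\,\mathcal{R}=\Ric(U,U).
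\end{equation}
The frame has three vectors if $U$ is timelike and two if $U$ is null. At a metric with constant coefficients, the linearized curvature is
\begin{equation}\label{lincurv}
\RR'[h](U,E,U,E)=-\tfrac12\big(\pr_U^2h_{EE}-2\pr_U\pr_Eh_{UE}+\pr_E^2h_{UU}\big).
\end{equation}

\subsection{A ray without conjugate points}

The light cone of $p$ may have many caustics, and there the decay in \eqref{H1} could fail. The next lemma lets us avoid them.

\begin{lemma}\label{lem:ray}
Some null geodesic through $p$, running from $t=0$ to $t=1$, contains no point conjugate to $p$.
\end{lemma}

\begin{proof}
Let $e_\alpha$ be an orthonormal frame at $p$, with $e_0$ the future normal of the slice. For $\omega\in\mathbb{S}^2$, let $\gamma_\omega$ be the geodesic with initial velocity $e_0+\omega^ie_i$. Put $T=1-t_0$. Since $\norm{\pr\g}_{L^1L^\infty}\le\ep_0$, the velocity changes by $O(\ep_0)$. So $\gamma_\omega$ reaches $\{t=1\}$, at a point $Z(\omega)$, after an affine length $l(\omega)=(1+O(\ep_0))T$.

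The area Jacobian of $Z$ for the induced metric is $|\det Y(l(\omega))|$, where $Y$ solves \eqref{jacobi} with $Y(0)=0$ and $Y'(0)=\mathrm{Id}$. Before the first conjugate point, $(\det Y)^{1/2}$ is concave, by the Raychaudhuri equation and \eqref{eve}. Let $G$ be the set of $\omega$ with no conjugate point in $t_0<t<1$, and let $G_+\subset G$ be the set with none in $t_0<t\le1$. The Jacobian is at most $l(\omega)^2$ on $G_+$ and vanishes on $G\setminus G_+$.

The compact set $J^+(p)\cap\{t=1\}$ contains a ball of radius $(1-C\ep_0)T$, and its boundary lies in $Z(G)$. The nearest point projection onto the ball is $1$-Lipschitz and maps this boundary onto the sphere. By the area formula,
$$4\pi(1-C\ep_0)T^2\le(1+C\ep_0)T^2|G_+|.$$
Thus $|G_+|>2\pi$. In the same way, the set of $\omega$ for which $\gamma_\omega$ has no point conjugate to $p$ in $0\le t<t_0$ has measure larger than $2\pi$. The two sets intersect.
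\end{proof}

\subsection{The profile of the lens}

In this subsection we use the constant metric $\g(p)$ on $\R^4$. Let $\U$ be a nonempty open conic subset of the cone of null covectors. A \emph{profile with directions in $\U$} is a tensor
$$\Hs(y)=\mathrm{Re}\int_\U e(\zeta)\,e^{i\zeta\cdot y}\,d\zeta .$$
Here $d\zeta$ is a smooth measure on the cone, $e\in C_c^\infty(\U)$, and $e(\zeta)$ is a complex symmetric trace free tensor which annihilates $\zeta^\sharp$ and the normal $e_0$. A profile solves the wave equation, and its linearized Ricci tensor, mean curvature and $\Gamma^\mu$ vanish.

\begin{lemma}\label{lem:profile}
There are a profile $\Hs$ with directions in $\U$ and a constant $\kappa_0>0$ with the following property. For every causal vector $U$ with $U^0=1$, there are a unit spacelike vector $E\perp U$ and a function $\chi\in C_c^\infty(\R)$ such that
\begin{equation}\label{focus}
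\int_\R\Big(2\chi(\tau)\,\RR'[\Hs]_{\tau U}(U,E,U,E)-\chi'(\tau)^2\Big)d\tau>\kappa_0 .
\end{equation}
\end{lemma}

\begin{proof}
Take nonparallel $\zeta_1,\zeta_2\in\U$, and nonzero real tensors $e_1,e_2$ as above. Consider first
$$\Hs^0=e_1\cos(\zeta_1\cdot y)+e_2\sin(\zeta_2\cdot y).$$
For a plane wave $e\,f(\zeta\cdot y)$, the expression \eqref{lincurv} equals $-\frac12f''e(Z,Z)$, where $Z=\zeta(U)E-\zeta(E)U$. If $\zeta(U)\neq0$, the plane orthogonal to $U$ and $\zeta^\sharp$ is spacelike and $e$ does not vanish on it. So $e(Z,Z)\ne0$ for some unit $E\perp U$. If $\zeta(U)=0$, then $U$ is parallel to $\zeta^\sharp$ and $e(Z,Z)=0$.

It follows that for each $U$ there is $E$ such that $\tau\mapsto\RR'[\Hs^0]_{\tau U}(U,E,U,E)$ is not identically zero. Indeed, if $\zeta_1(U)\neq0$, only the first wave contributes at $\tau=0$. If $\zeta_1(U)=0$, only the second wave contributes at all, and $\zeta_2(U)\ne0$.

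A small multiple of a suitable $\chi$ then makes the integral in \eqref{focus} positive for $\Hs^0$. The same $\chi$ works for nearby $U$, with nearby $E$. By compactness, \eqref{focus} holds for $\Hs^0$ with some constant $2\kappa_0$, using finitely many $\chi$ and a bounded set of $E$. Since $\Hs^0$ is a limit of profiles in $C^2_{loc}$, the lemma follows.
\end{proof}

\subsection{The linear wave}

Given a profile $\Hs$ and a constant $K\ge1$, put $a=(K/\la)^{1/2}$. Let $h$ be the solution of $Ph=0$ which has the same Cauchy data on $\{t=t_0\}$ as $a\Hs(\la(\cdot-p))$. By \eqref{energy},
\begin{equation}\label{henergy}
\norm{\pr h}_{L^\infty H^j}\les K^{1/2}\la^{j-1},\qquad j\ge0.
\end{equation}
The next lemma is deduced from Lemma \ref{lem:ray} in Appendix \ref{app:decay}.

\begin{lemma}\label{lem:decay}
There is a cone $\U$, depending only on $\g$ and $p$, such that for every profile with directions in $\U$,
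\begin{equation}\label{decay}
|\pr^\alpha h(t,x)|\les_\alpha a\la^{|\alpha|}(1+\la|t-t_0|)^{-1}\qquad\text{on }\M.
\end{equation}
Moreover, $\pr^2h\to0$ pointwise outside the union of the null geodesics through $p$.
\end{lemma}

\subsection{Proof of Theorem \ref{th:lens}}

Take $\U$ from Lemma \ref{lem:decay}, then $\Hs$ and $\kappa_0\le 1$ from Lemma \ref{lem:profile}. Fix $K=25/(\kappa_0\rho)$.

\medskip\noindent{\it Step 1: the metrics.} The bounds \eqref{henergy} and \eqref{decay} give \eqref{H1} with $\La=1$. The operators $\Phi'$, $\tau'$, $\Gamma'$ differ from their counterparts for the constant metric $\g(p)$ by lower order terms, and by top order terms whose coefficients vanish at $x_0$. These counterparts annihilate $\Hs$, and the Cauchy data of $\Hs$ are Schwartz functions. Hence $\Phi'h=\OO_{L^{6/5}}(a\la\cdot\la^{-5/2})$ and $(\tau'h,\Gamma'h)=\OO_{L^2}(a\la^{-3/2})$, which implies \eqref{H2}.

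Let $\tg=\g+h+w$ be given by Proposition \ref{prop:correct}. Splitting at frequency $\la^{1/2}$ and using \eqref{henergy}, \eqref{decay} and \eqref{W1}, we get
$$\norm{\tg-\g}_\varpi\les_K\varpi(\la^{1/2})+\la^{-1/7}\to0 .$$
In particular $\tg\in\Sm$ for large $\la$. By \eqref{W2}, $\pr^2w\to0$ in $L^\infty L^2$. By \eqref{henergy} and the equation, $\norm{\pr^2h}_{L^\infty L^2}\les K^{1/2}$. Since $\pr^2h\to0$ almost everywhere, it tends to zero in $L^q_{loc}$ for $q<2$.

\medskip\noindent{\it Step 2: the curvature near $p$.} The tensor $a^{-1}h(p+y/\la)$ has the same Cauchy data as $\Hs$. It solves an equation whose coefficients converge in $C^\infty_{loc}$ to those of the wave equation of $\g(p)$. So it converges to $\Hs$ in $C^\infty_{loc}$. By \eqref{W2} and \eqref{sob}, $|\pr^2w|\les\la^{4/3+\ep}$. By \eqref{crude}, the remaining terms in the curvature are $O(\la^{1+\ep})$. As $a\la^2=K^{1/2}\la^{3/2}$, we obtain
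\begin{equation}\label{core}
\RR(\tg)(p+y/\la)=a\la^2\big(\RR'[\Hs](y)+o(1)\big),
\end{equation}
locally uniformly in $y$. The Christoffel symbols of $\tg$ are $O(\la^{1/2+\ep})=o(\la)$.

\medskip\noindent{\it Step 3: conjugate points.} Suppose that, along a sequence $\la\to\infty$, the metric $\tg$ has a causal geodesic $\gamma$ through $p$ with no pair of conjugate points in $|t-t_0|<\rho$. Parametrize it affinely by $\tau$, with $\gamma(0)=p$ and $dt(\gamma'(0))=1$. Put $l=\rho/2$. Since $\norm{\pr\tg}_{L^1L^\infty}\le\ep_0$, the segment $|\tau|\le l$ lies in $|t-t_0|<\rho$. By Sturm's theory for \eqref{jacobi},
$$\mathcal{I}(Y):=\int_{-l}^l\big(|Y'|^2-\langle\mathcal{R}Y,Y\rangle\big)d\tau\ge0\qquad\text{whenever }Y(\pm l)=0 .$$

We may assume that $\gamma'(0)\to U$. Let $E$ and $\chi$ be as in Lemma \ref{lem:profile}, and choose the parallel frame so that $E_1(0)\to E$. Let $\eta$ be the piecewise linear function which equals $1$ on $[-l/2,l/2]$ and vanishes at $\pm l$. Put $S(\tau)=a\chi(\la\tau)$. We apply $\mathcal I$ to $(\eta+S)E_1$ and to $\eta E_i$ for $i\ge2$, and we add the results. Since $\tr\,\mathcal{R}=0$, the curvature outside the support of $S$ cancels exactly, and
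$$0\le\frac{12}{l}+\int\big(S'^2-\mathcal{R}_{11}(2S+S^2)\big)d\tau .$$
On the support of $S$, Step 2 gives $\gamma(\tau)=p+\tau U+o(\la^{-1})$, $\gamma'=U+o(1)$ and $E_1=E+o(1)$. By \eqref{core}, \eqref{focus} and $a^2\la=K$, the limit of the right-hand side is at most $24/\rho-K\kappa_0<0$. This contradiction proves Theorem \ref{th:lens}. \qed

\section{The causal geometry of a generic metric}\label{sec:generic}

We prove Theorem \ref{th:generic}.

\subsection{Stability of endpoints}

\begin{lemma}\label{lem:open}
Let $p$ be a $\rho$-endpoint of $\g\in\Sm$. If $\g'\in\V$ is uniformly close to $\g$ and $p'$ is close to $p$, then $p'$ is a $\rho$-endpoint of $\g'$.
\end{lemma}

\begin{proof}
Otherwise there are $\g_n\to\g$ uniformly, $p_n\to p$, and maximizing curves $\gamma_n$ of $\g_n$ through $p_n$, defined on $|t-t(p_n)|\le\rho$. Let $l_n$ be their lengths. They are uniformly Lipschitz, so a subsequence converges uniformly to a curve $\gamma$ through $p$.

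Fix $\ep>0$ and let $\g^\ep=\g-\ep\,dt^2$. For large $n$, we have $\g^\ep(\dot\gamma_n,\dot\gamma_n)\le\g_n(\dot\gamma_n,\dot\gamma_n)$. For the smooth metric $\g^\ep$, uniform limits of causal curves are causal and length is upper semicontinuous \cite{HE}. Letting $\ep\to0$, we find that $\gamma$ is causal for $\g$, with length at least $\limsup l_n$.

Since $p$ is a $\rho$-endpoint, $\gamma$ is not maximizing. As the slab is globally hyperbolic, the extremities of $\gamma$ are joined by a strictly longer timelike geodesic of $\g$. For large $n$, a $C^1$ small deformation of this geodesic joins the extremities of $\gamma_n$, is timelike for $\g_n$, and has length larger than $l_n$. This contradicts the choice of $\gamma_n$.
\end{proof}

\subsection{Generic points are endpoints}

Let $B$ range over a countable base of open balls in the interior of $\M$, and let $n\ge1$. Let $\V_{B,n}$ be the set of $\g\in\V$ for which, for some $\rho\le1/n$, a nonempty open subset of $B$ consists of $\rho$-endpoints.

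By definition, $\Sm$ is dense in $\V$. By Theorem \ref{th:lens}, every element of $\Sm$ is a limit of elements of $\Sm$ for which the center of $B$ is a $\rho$-endpoint with $\rho\le1/n$. By Lemma \ref{lem:open} and \eqref{crit}, these are interior points of $\V_{B,n}$. So $\V_{B,n}$ contains a dense open set, and $\bigcap_{B,n}\V_{B,n}$ is residual.

Let $\g$ belong to this intersection. For each $n$, the points which are $\rho$-endpoints for some $\rho\le1/n$ contain a dense open subset $D_n$ of $\M$. A subarc of a maximizing curve is maximizing, so every point of $\bigcap_nD_n$ is an endpoint. This proves the first statement.

\subsection{Absence of optical functions}\label{sec:nooptical}

Let $\g$ be as above. Suppose that $f$ is $C^1$ on an open ball $B$, with $df\neq0$ and $\g^{\alpha\beta}\pr_\alpha f\pr_\beta f=-c$, where $c\in\{0,1\}$. After changing the sign of $f$ if necessary, the continuous causal vectorfield $Z=-\mathrm{grad}\,f$ is future directed. For every future causal vector $W$,
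$$df(W)\ge c\,(-\g(W,W))^{1/2}.$$
Equality holds for $W=Z$, and $df(W)>0$ if $W$ is timelike.

Let $p\in B$ be an endpoint. By Peano's theorem, $Z/Z^0$ has an integral curve $\gamma$ through $p$. We restrict it to a short interval around $p$, so that all causal curves with the same extremities stay in $B$. If $c=1$, each of them has length at most the increment of $f$, which is the length of $\gamma$. If $c=0$, this increment vanishes, so each of them is null almost everywhere. In both cases $\gamma$ is maximizing, which is impossible. This proves Theorem \ref{th:generic}. \qed

\section{A waveguide and the Strichartz estimates}\label{sec:strich}

We prove Theorem \ref{th:strich}. The background is now $\m$. We use the notation
$$L=\pr_t+\pr_3,\quad\underline L=\pr_t-\pr_3,\quad\ell(t)=(t,0,0,t),\quad x'=(x_1,x_2),\quad\Ax=\{x'=0\},$$
and we denote by $\iota$ the exchange of $x_1$ and $x_2$. Conjugate points are no longer sufficient, since the beam has to be refocused in both transverse directions. A symmetry under $\iota$ will make each lens isotropic to leading order.

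\subsection{Construction of the metrics}

Let $\beta\ge0$ be a nonzero smooth function supported very close to $(0,0,1)\in\R^3$, even in $\xi_1$ and in $\xi_2$, and invariant under $\iota$. Let $e(\xi)$ be the trace free part of the projection of $dx_1^2-dx_2^2$ onto $\xi^\perp$. Define
$$\Hs(t,x)=\int e(\xi)\cos(t|\xi|+x\cdot\xi)\,\beta(\xi)\,d\xi .$$
This is a profile. It is invariant under $x_1\mapsto-x_1$ and under $x_2\mapsto-x_2$, and $\iota^*\Hs=-\Hs$. The size of $\beta$ is fixed in \eqref{normal} below. Put
$$\delta=\frac{2-s}{100},\quad N=\lfloor\la^\delta\rfloor,\quad\La=N^{3/2},\quad a=\Big(\frac N\la\Big)^{1/2},\quad t_j=\frac{j-1/2}{N},$$
$$h=a\sum_{j=1}^N\Hs\big(\la(\cdot-\ell(t_j))\big).$$
Note that $\La\le\la^{3/400}$. Since $|\pr^\alpha\Hs|\les(1+|t|)^{-1}$, the triangle inequality gives \eqref{H1} and
\begin{equation}\label{hL2}
(\la h,\pr h,\la^{-1}\pr^2h)=\OO_{L^2L^\infty}(\La).
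\end{equation}
The left-hand sides in \eqref{H2} vanish. Proposition \ref{prop:correct}, with $t_0=0$, gives a vacuum metric which we now call $\g=\m+u$, with $u=h+w$. It is in wave coordinates, its initial slice is maximal, and it is invariant under both reflections. Moreover,
$$\norm{u}_\varpi\les\La\la^{s-2}+\la^{-1/7}\to0 .$$
By \eqref{crude}, \eqref{hL2} and \eqref{W1}, $\N(u)=\OO_{L^2L^\infty}(\La^2\la^{1/2})$. The equation for $w$ then upgrades \eqref{W1} to
\begin{equation}\label{wL2}
(\la w,\pr w,\la^{-1}\pr^2w)=\OO_{L^2L^\infty}(\la^{-1/6}).
\end{equation}

We record a consequence. Let $\mathcal F(u)=F(u)\pr^2u+F(u)\pr u\,\pr u$, with smooth coefficients $F$, and let $\mathcal F_1$ and $\mathcal F_2$ be its linear and quadratic parts. By \eqref{hL2} and \eqref{wL2}, the quadratic terms containing $w$ are $\OO_{L^1L^\infty}(\La\la^{-1/6})$. By \eqref{crude}, the cubic terms are $\OO_{L^1L^\infty}(\La^3\la^{-1/2})$. Hence
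\begin{equation}\label{expand}
\mathcal F(u)=\mathcal F_1(u)+\mathcal F_2(h)+\OO_{L^1L^\infty}(\La\la^{-1/6}).
\end{equation}
Let $u_o=\frac12(u-\iota^*u)=h+\frac12(w-\iota^*w)$. The map $\N$ commutes with $\iota^*$, so $\iota^*\N_2(h)=\N_2(-h)=\N_2(h)$. Therefore \eqref{expand} gives
\begin{equation}\label{odd}
\square u_o=\tfrac12\big(\N(u)-\iota^*\N(u)\big)=\OO_{L^1L^\infty}(\La\la^{-1/6}).
\end{equation}

\subsection{The tidal force along the central ray}

Because of the two reflections, $\Ax$ is totally geodesic. For the same reason, the vectors $E_A=\pr_A/|\pr_A|$, $A=1,2$, are orthonormal, normal to $\Ax$ and parallel along $\Ax$. Since $h$ is odd under $\iota$, its components tangent to $\Ax$ vanish on $\Ax$. So the induced metric of $\Ax$ is that of $\m+w$.

Let $V=\pr_t+c\,\pr_3$ be the null vectorfield on $\Ax$ which is close to $L$, and let $\gamma(t)$ be its integral curve from the origin. It is a reparametrized null geodesic: $D_{\dot\gamma}\dot\gamma=\kappa\dot\gamma$. We have $|c-1|\les|w|$ and $|\kappa|\les|\pr w|$, so that
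\begin{equation}\label{ray}
|\gamma(t)-\ell(t)|\les\la^{-7/6+\ep},\qquad\norm{\kappa}_{L^2(0,1)}\les\la^{-1/6+\ep}.
\end{equation}
The tidal matrix is diagonal by symmetry, and trace free by \eqref{eve}. In the parameter $t$, the Jacobi equation is therefore
\begin{equation}\label{jac2}
\ddot Y_1-\kappa\dot Y_1+\mathcal{R}Y_1=0,\qquad\ddot Y_2-\kappa\dot Y_2-\mathcal{R}Y_2=0,
\end{equation}
where $\mathcal R$ now denotes the scalar $\frac12\big(\RR(V,E_1,V,E_1)-\RR(V,E_2,V,E_2)\big)$.

At a point of $\Ax$, $\mathcal R$ is an expression of the type $\mathcal F(u)$. By \eqref{lincurv}, its linear part is
$$\mathcal{R}_1(u)=-\tfrac14\Big(L\big(L(u_{11}-u_{22})-2\pr_1u_{L1}+2\pr_2u_{L2}\big)+(\pr_1^2-\pr_2^2)u_{LL}\Big).$$
Let $\mathcal T$ be the Fourier multiplier $(\xi_1^2-\xi_2^2)/(\xi_1^2+\xi_2^2)$. Since $\pr_1^2-\pr_2^2=\mathcal T(\square+L\underline L)$, we have
\begin{equation}\label{primitive}
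\begin{split}
\mathcal{R}_1(u)&=-L\,\Theta[u]-\tfrac14\mathcal T\square u_{LL},\\
\Theta[u]&:=\tfrac14\big(L(u_{11}-u_{22})-2\pr_1u_{L1}+2\pr_2u_{L2}+\mathcal T\underline Lu_{LL}\big).
\end{split}
\end{equation}

Let $\varsigma(t)=\Theta[\Hs](\ell(t))$. Its Fourier transform is supported near $\pm2$. Its derivative $-\mathcal R_1(\Hs)(\ell(t))$ is a Schwartz function, because the phase $|\xi|+\xi_3$ has no critical point on the support of $\beta$. This derivative is nonzero at $t=0$ when the support of $\beta$ is small. So $\varsigma$ is a nonzero Schwartz function, and we normalize $\beta$ by
\begin{equation}\label{normal}
\int_\R\varsigma^2\,dt=1 .
\end{equation}

\begin{lemma}\label{lem:tidal}
Let $\sigma_0(t)=a\la\sum_j\varsigma(\la(t-t_j))$. Along $\gamma$ we have $\mathcal{R}=-\dot\sigma+\mathcal E$, where
$$\norm{\sigma-\sigma_0}_{L^2(0,1)}+\norm{\mathcal E}_{L^1(0,1)}\les\La\la^{-1/6+\ep}.$$
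\end{lemma}

\begin{proof}
The operator $\mathcal T$ is bounded on $L^q(\R^3)$ for $1<q<\infty$. Taking $q$ large and using the Sobolev inequality, we see that it preserves a bound $\OO_{L^rL^\infty}(B)$ for any function which is also $\OO_{L^rL^2}(\la^C)$. This applies to $\pr h$, $\pr w$ and $\square u_o$. In particular,
\begin{equation}\label{theta}
\Theta[h]=\OO_{L^2L^\infty}(\La),\qquad\Theta[u_o-h]=\OO_{L^2L^\infty}(\la^{-1/6}).
\end{equation}

On $\Ax$, the expression $\mathcal{R}$ changes sign when $u$ is replaced with $\iota^*u$. Hence $\mathcal R_1(u)=\mathcal R_1(u_o)$ there. Also $\mathcal R_2(h)=\mathcal R_2(\iota^*h)=-\mathcal R_2(h)$, so $\mathcal R_2(h)=0$. By \eqref{expand}, \eqref{primitive} and \eqref{odd}, the function $\mathcal R+L\Theta[u_o]$ is $O(\La\la^{-1/6+\ep})$ in $L^1(\gamma)$.

Set $\sigma(t)=\Theta[u_o](\gamma(t))$. Then $\dot\sigma-L\Theta[u_o]=(c-1)\pr_3\Theta[u_o]$ obeys the same bound, by \eqref{wL2} and \eqref{theta}. This gives the estimate of $\mathcal E$. Since $\sigma_0(t)=\Theta[h](\ell(t))$, the estimate of $\sigma-\sigma_0$ follows from \eqref{ray} and \eqref{theta}.
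\end{proof}

\subsection{Stability of the waveguide}

\begin{lemma}\label{lem:guide}
The equations \eqref{jac2} have complex solutions such that, uniformly on $[0,1]$,
\begin{equation}\label{guide}
|Y_A|\sim1,\qquad\mathrm{Im}(\dot Y_A/Y_A)\sim N,\qquad A=1,2.
\end{equation}
\end{lemma}

\begin{proof}
We treat $Y=Y_1$. For $Y_2$, one changes the signs of $\sigma$ and $\mathcal E$. Put $\Pi=(\dot Y-\sigma Y)/N$. By Lemma \ref{lem:tidal},
$$\dot Y=N\Pi+\sigma Y,\qquad\dot\Pi=-\frac{\sigma^2}{N}Y+(\kappa-\sigma)\Pi+\frac{\kappa\sigma-\mathcal E}{N}Y .$$
We have $\norm{\sigma_0}_{L^1}\les\La\la^{-1/2}$ and $\norm{\sigma_0}_{L^2}\les\La$. By \eqref{ray} and Lemma \ref{lem:tidal}, each of $\sigma$, $\kappa$, $\kappa\sigma$, $\mathcal E$ and $\sigma^2-\sigma_0^2$ has $L^1$ norm $\les\La^2\la^{-1/6+\ep}\les\la^{-1/7}$.

On the cell $|t-t_j|\le1/(2N)$, the coefficients of the system thus differ by $O(\la^{-1/7})$ in $L^1$ from those of
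$$\dot Y=N\Pi,\qquad\dot\Pi=-\la\,\varsigma(\la(t-t_j))^2\,Y .$$
The latter coefficients are bounded in $L^1$ on the cell. By Gronwall's lemma and \eqref{normal}, the propagator is bounded within the cell. Across the cell it equals $T_0+O(\la^{-1/7})$, where
$$T_0=\begin{pmatrix}1&\frac12\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&\frac12\\0&1\end{pmatrix}=\begin{pmatrix}\frac12&\frac34\\-1&\frac12\end{pmatrix}.$$
The eigenvalues of $T_0$ are $e^{\pm i\pi/3}$, so $T_0$ is an isometry for some norm. Since $N\la^{-1/7}\to0$, the propagator is bounded on all of $[0,1]$.

Take $Y(0)=1$ and $\Pi(0)=i$. Then $|Y|+|\Pi|\les1$. The Wronskian identity gives
$$\mathrm{Im}(\overline Y\dot Y)=N\,\mathrm{Im}(\overline Y\Pi)=N\exp\int_0^t\kappa\sim N .$$
This implies $|Y|\gtrsim1$, and \eqref{guide} follows.
\end{proof}

For fixed $t'$, the function $\mathrm{Im}(\overline{Y_1(t')}Y_1(t))$ is a real solution of the first equation in \eqref{jac2} which vanishes at $t'$. It vanishes again when $\arg Y_1$ has increased by $\pi$. By \eqref{guide}, this takes a time $O(1/N)$. This proves the first statement of Theorem \ref{th:strich}.

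\subsection{A trapped beam}

We construct a Gaussian beam along $\gamma$ (see \cite{Ra}). Below, $C$ denotes absolute constants, and only finitely many derivatives are used. By \eqref{crude} and the equation, the derivatives of $\g$ are $O(\la^C)$.

Let $v(t,x_3)$ solve $Vv=0$ on $\Ax$ with $v(0,x_3)=x_3$, so that $\gamma=\{v=0\}\cap\Ax$. Since $\norm{\pr c}_{L^1L^\infty}\to0$, we have $\pr_3v\sim1$, and the higher derivatives of $v$ are $O(\la^C)$. The function $v$ is a null coordinate on the surface $\Ax$. Hence $\square_\Ax v=0$, and $\mathrm{grad}\,v=bV$ with $b\sim1$ is an affinely parametrized geodesic vectorfield. Define
$$\varphi=v+\tfrac12m_1(t)x_1^2+\tfrac12m_2(t)x_2^2,\qquad A(t)=(Y_1Y_2)^{-1/2},$$
where $m_B$ is determined by requiring that $D^2\varphi(E_B,E_B)=b\dot Y_B/Y_B$ on $\gamma$. The Christoffel symbols are real, so $\mathrm{Im}\,m_B\sim N$ by \eqref{guide}. Also $|A|\sim1$, and $m_B$, $A$ and their derivatives are $O(\la^C)$. Let
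$$G=\g^{\alpha\beta}\pr_\alpha\varphi\,\pr_\beta\varphi,\qquad J=2\g^{\alpha\beta}\pr_\alpha\varphi\,\pr_\beta A+A\,\square_\g\varphi .$$
Both functions are even in $x_1$ and in $x_2$, and $G$ vanishes on $\Ax$. On $\gamma$, the $E_B$ are eigenvectors of $D^2\varphi$, with eigenvalues $M_B=b\dot Y_B/Y_B$. The Ricci identity and \eqref{jac2} give, on $\gamma$,
$$\tfrac12D^2G(E_B,E_B)=b\dot M_B+M_B^2+b^2\RR(V,E_B,V,E_B)=0,$$
$$J=2b\dot A+(M_1+M_2)A=0.$$
By Taylor's formula,
\begin{equation}\label{GJ}
|G|\les\la^C\big(|x'|^4+|v||x'|^2\big),\qquad|J|\les\la^C\big(|x'|^2+|v|\big).
\end{equation}

Let $f(z)=\int e^{i\theta z}\beta_0(\theta)d\theta$, where $\beta_0\in C_c^\infty(1,2)$ is nonnegative and nonzero. Then $f'(0)\neq0$, and $|f^{(j)}(z)|\les_{j,n}(1+|z|)^{-n}e^{-\mathrm{Im}\,z}$ for $\mathrm{Im}\,z\ge0$. Let $\mu=\la^{C_0}$, with $C_0$ a large absolute constant, and put
$$\Psi=A\,f(\mu\varphi),\qquad\square_\g\Psi=\mu^2AGf''+\mu Jf'+(\square_\g A)f .$$
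At each time, $\Psi$ decays rapidly away from the set $\{\mu|\mathrm{Re}\,\varphi|+\mu N|x'|^2\les1\}$. The volume of this set is comparable to
$$\Omega=\mu^{-2}N^{-1}.$$
Since $|v|\le|\mathrm{Re}\,\varphi|+\la^C|x'|^2$, the bounds \eqref{GJ} give
$$\mu^2|G|+\mu|J|\les\la^C(1+\mu|\mathrm{Re}\,\varphi|+\mu|x'|^2)^2 .$$
Each further derivative costs at most a factor $\la^C\mu$. Also, $|\pr_3\Psi|\gtrsim\mu$ where $\mu|\varphi|$ is small. Consequently, for $0\le t\le1$, $0\le j\le2$ and $2\le q\le\infty$,
\begin{equation}\label{beam}
\norm{\pr\Psi}_{H^j}\les\mu^{1+j}\Omega^{1/2},\quad\norm{\square_\g\Psi}_{H^j}\les\la^C\mu^j\Omega^{1/2},\quad\norm{\pr\Psi}_{L^q}\gtrsim\mu\,\Omega^{1/q}.
\end{equation}

\subsection{End of the proof of Theorem \ref{th:strich}}

Let $\psi$ solve $\square_\g\psi=0$ with the Cauchy data of $\Psi$ at $t=0$. Since $\norm{\pr\g}_{L^1L^\infty}\le1$, the energy estimate for $\square_\g$ holds uniformly in $\la$. We commute with $\nabla$ at most twice. The terms which contain higher derivatives of $\g$ are of lower order, and cost only factors $\la^C$. By \eqref{beam},
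$$\norm{\pr(\psi-\Psi)}_{L^\infty H^j}\les\la^C\mu^j\Omega^{1/2},\qquad0\le j\le2.$$
Let $1/r+1/q=1/2$. The Gagliardo--Nirenberg inequality and $\Omega\le\mu^{-2}$ give
$$\norm{\pr(\psi-\Psi)}_{L^\infty L^q}\les\la^C\mu^{3/r}\Omega^{1/2}\le\la^C\mu^{-1/2}\cdot\mu\,\Omega^{1/q}.$$
For $C_0$ large, this is negligible compared with the lower bound in \eqref{beam}. Hence, for $0\le\nu\le2$,
$$\frac{\norm{\pr\psi}_{L^rL^q}}{\norm{\pr\psi(0)}_{H^\nu}}\gtrsim\mu^{-\nu}\Omega^{-1/r}=\mu^{2/r-\nu}N^{1/r}.$$
Since $N\sim\mu^{\delta/C_0}$, the right-hand side tends to infinity if $\nu<(2+\delta/C_0)/r$. The same then holds for the real or the imaginary part of $\psi$. This proves Theorem \ref{th:strich} with $c_0=1/(100C_0)$. \qed

\appendix

\section{Appendix to section \ref{sec:correct}: proof of Lemma \ref{lem:data}}\label{app:data}

All functions in this proof live on $\{t=t_0\}$. Let $(\bar g,k)$ and $(\bar g_h,k_h)$ be the data induced by $\g$ and by $\g+h$. For $z=(f,X)$, with $f$ a function and $X$ a one-form, set
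$$\bar g_z=\bar g_h+f\delta_{ij},\qquad k_z=\big(k_h+\pr_iX_j+\pr_jX_i\big)^\circ+\tfrac13(\tr_{\bar g}k)\,\bar g_z ,$$
where $\circ$ denotes the trace free part for $\bar g_z$. The mean curvature of $(\bar g_z,k_z)$ is that of $(\bar g,k)$.

The expression $\Phi(\bar g_z,k_z)$ has the form $\nabla(FZ)+FZZ$. Here $Z=(\pr\g,\pr h,\nabla z)$, and each $F$ is a smooth function of $(\g,h,f)$. It vanishes when $h=0$ and $z=0$, so we may expand it as
$$\Phi(\bar g_z,k_z)=\mathcal Az+\mathcal Bh+\mathcal Q(h,z),$$
with $\mathcal A$, $\mathcal B$ linear and $\mathcal Q$ at least quadratic. For $j\ge2$, let
$$\norm{\phi}_{(j)}=\sum_{|\alpha|\le j}\la^{-|\alpha|}\norm{\nabla^\alpha\phi}_{L^2},\qquad\norm{\phi}_{Y_j}=\norm{\phi}_{\dot H^{-1}}+\la^{-1}\sum_{|\alpha|\le j-1}\la^{-|\alpha|}\norm{\nabla^\alpha\phi}_{L^2}.$$

\medskip\noindent{\it The operator $\mathcal A$.} For $\g=\m$, we have $\mathcal Az=(-2\Delta f,\ \Delta X+\frac13\nabla\mathrm{div}X)$. This is an isomorphism from $\dot H^1$ to $\dot H^{-1}$. In general, $\mathcal A$ differs from this operator by terms
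$$\nabla(b_0\nabla z+b_1z)+b_1\nabla z+b_2z,\qquad\norm{b_0}_{L^\infty}+\norm{b_1}_{L^3}+\norm{b_2}_{L^{3/2}}\les\ep_0,$$
by \eqref{crit}. Since $\dot H^1\subset L^6$ and $L^{6/5}\subset\dot H^{-1}$, the operator $\mathcal A$ is still an isomorphism if $\ep_0$ is small. It is uniformly elliptic with smooth coefficients, so
$$\norm{\nabla z}_{(j)}\les\norm{\mathcal Az}_{Y_j}.$$

\medskip\noindent{\it The term $\mathcal Bh$.} It is the sum of $\Phi'h$ and of terms $\nabla(F\tau'h)$ and $F\,\pr\g\,\tau'h$. By \eqref{H2} and the Sobolev inequality, $\norm{\mathcal Bh}_{Y_j}\les\la^{-3/2+\ep}$.

\medskip\noindent{\it The term $\mathcal Q$.} Let $n=\norm{\pr h}_{(j)}+\norm{\nabla z}_{(j)}$. Then $\norm{(h,z)}_{L^6}\les n$ and
$$\norm{(h,z)}_{L^\infty}+\norm{(\pr h,\nabla z)}_{L^3}+\la^{-1}\norm{(\pr h,\nabla z)}_{L^\infty}\les\la^{1/2}n .$$
For the $\dot H^{-1}$ norm, we estimate the terms under the divergence in $L^2$ and the others in $L^{6/5}$. For the higher norms, we use the Moser inequalities. If $\la^{1/2}n$ is small, this gives $\norm{\mathcal Q}_{Y_j}\les\la^{1/2}n^2$. In the same way, $\mathcal Q$ is Lipschitz in $z$ with constant $O(\la^{1/2}n)$.

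\medskip
By \eqref{H1}, $\norm{\pr h}_{(j)}\les\La\la^{-1+\ep}$. For large $\la$, the map $z\mapsto-\mathcal A^{-1}(\mathcal Bh+\mathcal Q(h,z))$ is therefore a contraction on a small ball for the norm $\la^{1/2}\norm{\nabla z}_{(j)}$. By uniqueness, the fixed point does not depend on $j$, and it satisfies $\nabla z=\OO_{L^2}(\La^2\la^{-3/2})$. For fixed $\la$, elliptic regularity gives $\nabla z\in H^\infty$.

We now set $\tg_{ij}=(\bar g_z)_{ij}$ and $\tg_{0\alpha}=(\g+h)_{0\alpha}$. For any metric, $\pr_t\tg$ is determined by $\nabla\tg$, the second fundamental form and $\Gamma^\mu$, through a linear formula whose coefficients are smooth in $\tg$. We define $\pr_t\tg$ by this formula, with the values $k_z$ and $\Gamma^\mu(\g)$. Subtracting the same formula for $\g+h$, we find that $\pr_tw$ is a combination of
$$\nabla z,\qquad f\,\pr(\g+h),\qquad\tr_{\bar g_h}k_h-\tr_{\bar g}k,\qquad\Gamma^\mu(\g+h)-\Gamma^\mu(\g).$$
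The last two terms equal $\tau'h$ and $\Gamma'h$, up to terms $Fh\,\pr h$ and $F\,\pr\g\,hh$. So all four are $\OO_{L^2}(\La^2\la^{-3/2})$. When $\g=\m$, every step commutes with reflections. \qed

\section{Appendix to section \ref{sec:lens}: proof of Lemma \ref{lem:decay}}\label{app:decay}

The Cauchy data of $a^{-1}h$ have the form
$$\int e^{i\la(x-x_0)\cdot\xi}\big(A_0(\xi),\la A_1(\xi)\big)d\xi,\qquad A_0,A_1\in C_c^\infty(\R^3\setminus0).$$
They are $O(\la^{-\infty})$ in every Sobolev norm away from $x_0$. By finite speed of propagation, we may work in a compact set. The principal symbol of $P$ is scalar, with two simple roots $\tau_\pm(t,x,\xi)$, so geometrical optics applies as for a single equation.

\medskip\noindent{\it Short times.} There is $t_1>0$, depending only on $\g$ and $p$, such that for $|t-t_0|\le t_1$,
$$a^{-1}h=\sum_\pm\int e^{i\la\phi_\pm(t,x,\xi)}A_\pm(t,x,\xi;\la)\,d\xi+O(\la^{-\infty}).$$
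Here $\pr_t\phi_\pm=\tau_\pm(t,x,\nabla\phi_\pm)$, with $\phi_\pm=(x-x_0)\cdot\xi$ at $t=t_0$. The amplitudes are bounded in $C^\infty$ and supported in a fixed compact set of $\xi\neq0$. We have
$$\pr_\xi^2\phi_\pm=(t-t_0)\pr_\xi^2\tau_\pm+O(|t-t_0|^2),$$
and $\pr_\xi^2\tau_\pm$ has rank two. Stationary phase in two variables gives \eqref{decay} for $|t-t_0|\le t_1$. This is the usual dispersive estimate.

\medskip\noindent{\it Later times.} We use the global theory of oscillatory solutions in section 1 of \cite{Du}. It states that $a^{-1}h$ is, on all of $\M$, an oscillatory function attached to the Lagrangian manifold swept out by the null bicharacteristics from $p$. Its principal symbol solves a homogeneous linear transport equation along them. Locally, it is a finite sum of integrals
\begin{equation}\label{lagr}
\la^{(d-3)/2}\int_{\R^d}e^{i\la\phi(t,x,\theta)}A(t,x,\theta;\la)\,d\theta,
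\end{equation}
with bounded compactly supported amplitudes. One may take for $d$ the corank of the projection from the Lagrangian to $\M$ at the point considered. Since $t$ is a submersion on the Lagrangian, $d\le3$. Away from $p$ and from its conjugate points, the Lagrangian is locally the conormal bundle of a smooth piece of the light cone, and $d=1$. Off the light cone, $h$ and its derivatives are $O(\la^{-\infty})$, which proves the last statement of the lemma.

Let $\U$ be a narrow conic neighborhood of the covector at $p$ of the geodesic of Lemma \ref{lem:ray}. By continuity, the geodesics with directions in $\pm\overline\U$ have no point conjugate to $p$ in $|t-t_0|\ge t_1$. At $p$, the principal symbol of $a^{-1}h$ is that of $\Hs$, so it is supported in $\pm\U$. Thus $a^{-1}h$ is the sum of two terms.

The first is carried by the bicharacteristics issuing from $\pm\U$. For $|t-t_0|\ge t_1$ it has the form \eqref{lagr} with $d=1$, so it is $O(\la^{-1})$. The second has vanishing principal symbol. It is therefore $\la^{-1}$ times a sum of integrals \eqref{lagr} with $d\le3$, so it is $O(\la^{-1})$ as well. Each derivative costs a factor $\la$. This gives \eqref{decay} for $|t-t_0|\ge t_1$. \qed

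\end{document}
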